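# A Rogers–Schmidt theorem for orthogonal groups, and Khinchin's theorem on quadrics without monotonicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Q$ be a nondegenerate integral quadratic form in $n\ge7$ variables, or a definite one in $n\ge 5$ variables. We prove that for every Borel set $C\subset\mathbb R^n$ and almost every $g\in \mathrm O(Q)$, the set $g\mathbb Z^n\cap C$ is infinite exactly when the Hardy–Littlewood volume of $C$ is infinite. We also prove an asymptotic formula with a power saving. It follows that Khinchin's theorem on these quadrics holds for arbitrary approximation functions. This includes the analogue of the Duffin–Schaeffer conjecture for rational points on the spheres $S^d$, $d\ge4$.

## 1. Introduction

### 1.1 Previous results

Gorodnik and Shah [GS] proved a volume principle for a hyperboloid $\{Q=m\}$, $m\neq0$, in at least four variables. Almost every cusp defined by a quasi-conformal function $\psi$ contains infinitely many integer points if and only if it has infinite volume.

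The model for such a principle is Schmidt's theorem [Sc] for $\mathrm{SL}_n$, which rests on Rogers' variance bound [Ro]. It allows every Borel set and counts the points. Kelmer and Yu [KY1] proved the symplectic analogue. Both groups are transitive on $\mathbb R^n\smallsetminus0$. For orthogonal groups, the best results I know besides [GS] are the following.

* **Rational points.** Khinchin's theorem holds on spheres and quadrics under monotonicity or regularity assumptions on $\psi$ [KM, FKMS]. Counting versions are in [AG, KY2, Pf].
* **The light cone.** Kelmer and Yu [KY3] recently treated all Borel subsets of the cone $Q=0$ in signature $(n-1,1)$, using Eisenstein series. They deduce a quantitative Khinchin theorem on ellipsoids for decreasing $\psi$.
* **Restricted denominators.** Ghosh, Gorodnik and Nevo [GGN] proved partial Khinchin theorems for $S$-integral points. For definite forms, Sardari [Sa] found the optimal exponent. He used a variance bound for caps on a single level $Q=m$, which loses a factor $m^\varepsilon$.

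This paper treats arbitrary Borel sets, on all levels $Q=m$ simultaneously.

### 1.2 Results

Write $Q(x)=\frac12B(x,x)$ and $B(x,y)=x^TAy$, where $A$ is a symmetric integer matrix with even diagonal and $\Delta=|\det A|\ne0$. We assume one of the following.

* **(D)** $Q$ is positive definite, $n\ge5$, and $\kappa$ is any number in $(1+\frac4n,\,2)$.
* **(I)** $Q$ has any signature, $n\ge7$, and $\kappa=\frac32+\frac1n$.

Implied constants may depend on $Q$ and $\kappa$. Let $G=\mathrm O(Q)(\mathbb R)$ and $\Gamma=\mathrm O(Q)(\mathbb Z)$, and give $G/\Gamma$ its invariant probability measure. For $m\in\mathbb R$, let $\lambda_m$ be the measure $dx/dQ$ on $X_m=\{x\ne0:Q(x)=m\}$. For $m\in\mathbb Z$ put
$$\sigma_p(m)=\lim_{k\to\infty} p^{-k(n-1)}\#\{x \bmod p^k:Q(x)\equiv m\},\qquad \mathfrak S(m)=\prod_p\sigma_p(m).$$
For a Borel set $C\subset\mathbb R^n$ define
$$\operatorname{vol}(C)=\sum_{m\in\mathbb Z}\mathfrak S(m)\lambda_m(C),\qquad N(g,C)=\#\{x\in\mathbb Z^n\smallsetminus0:\ gx\in C\}.$$

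**Theorem 1.** *For every Borel set $C$ with $\operatorname{vol}(C)<\infty$,*
$$\int_{G/\Gamma}|N(g,C)-\operatorname{vol}(C)|^2\,dg\ll \operatorname{vol}(C)+\operatorname{vol}(C)^\kappa .$$

**Theorem 2.** *Let $C$ be any Borel set. For almost every $g\in G$,*
$$N(g,C)=\infty\iff\operatorname{vol}(C)=\infty .$$
*If $C_1\subset C_2\subset\cdots$ are Borel sets with finite volumes $V_i\to\infty$, then for almost every $g$, as $i\to\infty$,*
$$N(g,C_i)=V_i+O\big(V_i^{\kappa/2}(\log V_i)^{3/2}\big).$$

Suppose now that $X=X_1$ is nonempty, and fix a Euclidean norm on $\mathbb R^n$. Let $b_v(r)$ be the $\lambda_1$-measure of the ball of radius $r$ about $v\in X$. Let $\mathcal M$ be the set of $m\ge1$ that $Q$ represents over every $\mathbb Z_p$.

**Theorem 3.** *Let $\psi:\mathbb N\to[0,\infty)$ be any bounded function, and put*
$$N_\psi(v,M)=\#\Big\{x\in\mathbb Z^n:\ 1\le Q(x)\le M,\ \Big\|\tfrac{x}{\sqrt{Q(x)}}-v\Big\|<\psi(Q(x))\Big\}.$$
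*If $\sum_{m\in\mathcal M}m^{n/2-1}\psi(m)^{n-1}$ converges, then $N_\psi(v,M)$ is bounded for almost every $v\in X$. If it diverges, then for almost every $v\in X$,*
$$N_\psi(v,M)\sim\Psi(v,M):=\sum_{m\le M}\mathfrak S(m)\,m^{n/2-1}\,b_v(\psi(m)).$$
*In case (D), with the norm $\sqrt Q$, the error is $O(\Psi^{1/2+2/n+\varepsilon})$.*

**Theorems 1–3 also hold for primitive vectors.** One then uses primitive $x$ in defining $\sigma_p$, $\mathfrak S$ and $\mathcal M$.

**Corollary 4.** *Let $\psi:\mathbb N\to[0,\infty)$ be any bounded function.*

*(a) Let $d\ge4$. Almost every, or almost no, $v\in S^d$ admits infinitely many reduced $p/q\in S^d$ with $\|v-p/q\|<\psi(q)$, according as $\sum_q q^{d-1}\psi(q)^d$ diverges or converges.*

*(b) Let $Q=x_1^2\pm\dots\pm x_n^2$ satisfy (D) or (I). The system*
$$Q(x)-y^2=1,\qquad \|v-x/y\|<\psi(y)$$
*has infinitely many solutions $(x,y)\in\mathbb Z^n\times\mathbb N$ for almost every, or almost no, $v\in X$, according as $\sum_y y^{n-2}\psi(y)^{n-1}$ diverges or converges.*

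*(c) In case (D), let $m\in\mathcal M$, and let $E\subset X$ be Borel with $t=m^{n/2-1}\lambda_1(E)\ge1$. The probability that $gE$ misses $m^{-1/2}\mathbb Z^n$ is $O(t^{\kappa-2})$.*

Part (a) is the Duffin–Schaeffer statement for spheres. It allows any set of denominators, so it gives the exact Khinchin law for $S$-integral points and for prime denominators. Part (b) answers the opening question of [GS], in these dimensions, with no regularity assumption. Part (c) gives almost-covering at the optimal scale, without the loss $m^\varepsilon$.

Rogers' bound $O(\operatorname{vol}C)$ is false for orthogonal groups. Section 6 shows that Theorem 1 can fail for every $\kappa<1+2/n$. I do not treat definite forms with $n\le4$ or indefinite forms with $n\le6$, so the earlier results are not superseded there. On the Lorentzian light cone, [KY3] has a better exponent.

### 1.3 Method

Let
$$\lambda=\sum_{m\in\mathbb Z}\lambda_m,\qquad e(t)=e^{2\pi it}.$$
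Siegel's formula for pairs of vectors reduces the variance to the bilinear forms
$$\mathcal B_\alpha(f,h)=\iint f(x)h(y)\,e(\alpha B(x,y))\,d\lambda(x)\,d\lambda(y).$$
The main observation is that $\lambda=\sum_{t\in\mathbb Z}e(tQ(x))\,dx$. Hence $\lambda$ differs from Lebesgue measure by a distribution with bounded Fourier transform. Using this in each variable in turn gives a power saving for $\mathcal B_\alpha$, with no smoothness assumption on $f$ or $h$.

The duality argument in Lemma 6 is that of Tomas [To], and the bisection in Proposition 8 is in the spirit of Christ and Kiselev [CK]. For caps on a single sphere, the mass formula for pairs was used in [BRS] and the theta correspondence in [Sa].

## 2. Fourier analysis on the integral level sets

In this section $n\ge5$ and $\hat u(y)=\int u(x)e(B(x,y))\,dx$. The same notation is used for measures. The norms $\|\cdot\|_p$ and the size $|S|$ of a set refer to Lebesgue measure. Throughout the paper $W=1+V$.

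Let $\beta_\alpha(V)$ be the supremum of $|\mathcal B_\alpha(f,h)|$ over Borel functions with $|f|,|h|\le F$, where $0\le F\le1$ and $\int F\,d\lambda\le V$. Trivially $\beta_\alpha(V)\le V^2$.

**Lemma 5.** *For $u\in L^1\cap L^2(\mathbb R^n)$,*
$$\int|\hat u|^2d\lambda\ll\|u\|_2^2+\|u\|_1^{4/n}\|u\|_2^{2-4/n}.$$

*Proof.* Put $J(t)=\int|\hat u(y)|^2e(tQ(y))\,dy$. For $t\ne0$, the Fourier transform of $e(tQ)$ has constant modulus $\Delta^{-1/2}|t|^{-n/2}$. Together with Plancherel's theorem this gives
$$|J(t)|\ll\min\big(\|u\|_2^2,\ |t|^{-n/2}\|u\|_1^2\big).$$
Hence $\sum_{t\in\mathbb Z}|J(t)|$ satisfies the claimed bound.

The function $\rho(s)=\sum_{m\in\mathbb Z}\int|\hat u|^2d\lambda_{m+s}$ on $\mathbb R/\mathbb Z$ has Fourier coefficients $J(t)$. So $\rho\le\sum|J(t)|$ almost everywhere. Inserting cutoffs from $C_c(\mathbb R^n\smallsetminus0)$ shows that $\rho$ is an increasing limit of continuous functions. The bound therefore holds everywhere, in particular at $s=0$. ∎

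**Lemma 6.** *If $|f|\le1$ and $\int|f|\,d\lambda\le V$, then for $t>0$,*
$$\big|\{|\widehat{f\lambda}|>t\}\big|\ll Vt^{-2}+(Vt^{-2})^{n/(n-2)}. \tag{1}$$
*Moreover $\|\widehat{f\lambda}\|_4^4\ll V^2W$.*

*Proof.* Let $S$ be a subset of finite measure of the set in (1). Choose $u$ with $|u|=1_S$ and $u\,\widehat{f\lambda}\ge0$. By Cauchy–Schwarz and Lemma 5,
$$t|S|\le\int u\,\widehat{f\lambda}\,dy=\int f\hat u\,d\lambda\ll V^{1/2}\big(|S|^{1/2}+|S|^{1/2+1/n}\big).$$
This gives (1).

Now integrate (1) against $t^3dt$ over $0<t\le V$, using $|\widehat{f\lambda}|\le V$. The integral converges at $0$ because $2n/(n-2)<4$. It is $\ll V^3+V^{4-n/(n-2)}\ll V^2W$. ∎

**Proposition 7.** *For every signature and every $\alpha\ne0$,*
$$\beta_\alpha(V)\ll VW^{1/2+1/n}|\alpha|^{-(n-2)/4}.$$

*Proof.* Put $R=|\alpha|^nW^2$. The claim reads $\beta_\alpha(V)\ll VWR^{-(n-2)/(4n)}$. This is trivial for $R\le1$, so let $R\ge1$.

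Let $u$ be the image of the measure $(f\lambda)*(f\lambda)$ under $x\mapsto\alpha x$. Then $\hat u(y)=\widehat{f\lambda}(\alpha y)^2$, which lies in $L^2$ by Lemma 6. So $u$ is a function, and
$$\|u\|_1^2\le V^4\le V^2W^3,\qquad \|u\|_2^2\ll|\alpha|^{-n}V^2W=V^2W^3/R .$$
Lemma 5 gives
$$\int|\widehat{f\lambda}(\alpha y)|^4d\lambda(y)\ll V^2W^3R^{-1+2/n}.$$
By Hölder's inequality,
$$|\mathcal B_\alpha(f,h)|\ll V^{3/4}\big(V^2W^3R^{-1+2/n}\big)^{1/4}\le VWR^{-(n-2)/(4n)}.\qquad∎$$

**Proposition 8.** *If $Q$ is positive definite and $0<|\alpha|\le1$, then*
$$\beta_\alpha(V)\ll|\alpha|^{-n/2}V\log(2+V)+|\alpha|^{1-n/2}V^{1+1/n}.$$

*Proof.* Suppose first that $f$ is supported in $\{Q\le R^2\}$ and $h$ in $\{Q\ge R^2\}$, for some $R\ge1$.

The function $\Phi(y)=\widehat{f\lambda}(\alpha y)$ has frequencies of size $O(R)$. Hence $\Phi=\Phi*\eta_R$, where $\eta_R(y)=R^n\eta(Ry)$ for a fixed even Schwartz function $\eta$. Thus
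$$\mathcal B_\alpha(f,h)=\int\Phi\, h_1\,dy,\qquad h_1=(h\lambda)*\eta_R .$$
Clearly $\|h_1\|_1\ll V$.

Consider a ball of radius $1/R$ containing a point with $Q=r^2\ge R^2$. It meets $O(r/R)$ of the sets $X_m$ with $m\in\mathbb N$, each in $\lambda_m$-measure $O(R^{1-n}/r)$. So its $\lambda$-measure is $O(R^{-n})$. It follows that $\|h_1\|_\infty\ll1$.

By (1),
$$|\mathcal B_\alpha(f,h)|\ll\int_0^\infty\min\Big(V,\ |\alpha|^{-n}\big(Vt^{-2}+(Vt^{-2})^{\frac n{n-2}}\big)\Big)dt\ll D(V),$$
where $D(V)=|\alpha|^{-n/2}V+|\alpha|^{1-n/2}V^{1+1/n}$.

Now let $f,h$ be general. Since $\lambda$ has no atoms, we can partition $\mathbb R^n$ into a subset of $\{Q\le R^2\}$ and a subset of $\{Q\ge R^2\}$, for some $R\geq1$, each carrying half the mass of $F\lambda$. The form $\mathcal B_\alpha$ is symmetric, so the estimate above applies to both cross terms. Therefore
$$\beta_\alpha(V)\le2\beta_\alpha(V/2)+O(D(V)).$$
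Iterate $j$ times, where $W\le2^j<2W$. The remaining term is $2^j\beta_\alpha(2^{-j}V)\le 2^{-j}V^2\le V$, and the other terms sum to the claimed bound. ∎

## 3. Siegel's formula and case (I)

Let $\mathbf G=\mathrm O(Q)$. The symbols $\mathbb E$ and $\operatorname{Var}$ refer to the invariant probability measure on $\mathbf G(\mathbb A)/\mathbf G(\mathbb Q)$. Let $\mathbf e$ be the character of $\mathbb A/\mathbb Q$ with real component $e$. Give $\mathbb A^n$ the product of Lebesgue measure and the Haar measures for which $\mathbb Z_p^n$ has mass one. For a function $F$ on $\mathbb R^n$ put
$$\varphi=F\otimes1_{\widehat{\mathbb Z}^n},\qquad S_F(g)=\sum_{0\ne x\in\mathbb Q^n}\varphi(gx).$$

We use Siegel's formula in Weil's form [We], with the terms of lower rank removed from both sides. It states that if $r\in\{1,2\}$, $n>2r+2$, and $\Phi$ is a Schwartz–Bruhat function on $(\mathbb A^n)^r$, then
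$$\mathbb E\sum_{\substack{x_1,\dots,x_r\in\mathbb Q^n\\ \text{independent}}}\Phi(gx_1,\dots,gx_r)=\sum_{\xi\in\operatorname{Sym}_r(\mathbb Q)}\int\Phi(x)\,\mathbf e\Big(\tfrac12\sum_{i,j}\xi_{ij}B(x_i,x_j)\Big)dx, \tag{2}$$
with absolute convergence.

Take $r=1$ and $F\in C_c^\infty(\mathbb R^n\smallsetminus0)$. Poisson summation over each coset $\xi+\mathbb Z$ gives
$$\mathbb E\,S_F=\int F\,d{\operatorname{vol}}. \tag{3}$$
This is an identity of Radon measures on $\mathbb R^n\smallsetminus0$, so it holds for all Borel $F\ge0$.

We also need the standard fact that, for $n\ge5$,
$$\mathfrak S(m)\asymp1\ \text{ if } m\in Q(\mathbb Z_p^n)\text{ for all }p,\qquad \mathfrak S(m)=0\ \text{ otherwise.} \tag{4}$$
Indeed, the expansion of $\sigma_p$ in Gauss sums converges absolutely. It shows that $\sigma_p$ is continuous on $\mathbb Z_p$ and equals $1+O(p^{1-n/2})$. Since $Q$ is isotropic over $\mathbb Q_p$, every value in the compact set $Q(\mathbb Z_p^n)$ is taken at a nonzero vector. So $\sigma_p$ is positive on that set, hence bounded below there. The same argument applies to the primitive density $\sigma_p(m)-p^{2-n}\sigma_p(m/p^2)$.

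The main estimate is the following.

**Proposition 9.** *Assume (D) or (I). Let $F\in C_c^\infty(\mathbb R^n\smallsetminus0)$ with $0\le F\le1$, and put $V=\int F\,d\lambda$. Then $\operatorname{Var}S_F\ll VW^{\kappa-1}$.*

We first make some preparations that serve both cases. For $\xi=\begin{pmatrix}a&\alpha\\ \alpha&b\end{pmatrix}\in\operatorname{Sym}_2(\mathbb Q)$ put
$$I(a,\alpha,b)=\iint\varphi(x)\varphi(y)\,\mathbf e\big(aQ(x)+\alpha B(x,y)+bQ(y)\big)\,dx\,dy,$$
$$\nu(\xi)=\prod_p\nu_p(\xi),\qquad \nu_p(\xi)=\max\big(1,|a|_p,|\alpha|_p,|b|_p,|ab-\alpha^2|_p\big).$$
By the Smith normal form, $\nu_p(\xi)$ is the index of $\{w\in\mathbb Z_p^2:\xi w\in\mathbb Z_p^2\}$ in $\mathbb Z_p^2$.

**Lemma 10.** *(i) For $F$ as in Proposition 9,*
$$\Big|\sum_{i,j\in\mathbb Z}I(a+i,\alpha,b+j)\Big|\le\Delta\,\nu(\xi)^{-n/2}\beta_\alpha(V).$$

*(ii) If $\nu(\xi)=\nu$, then $\alpha\in\nu^{-1}\mathbb Z$. For each such $\alpha$ there are at most $\tau(\nu)\nu$ choices of $(a,b)$ modulo $\mathbb Z^2$, where $\tau$ is the divisor function.*

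*Proof.* (i) Factor $I=I_\infty\prod_pI_p$. The factors $I_p$ do not depend on $i,j$.

The image of $F(x)F(y)e(\alpha B(x,y))\,dx\,dy$ under $(x,y)\mapsto(Q(x),Q(y))$ has a smooth, compactly supported density. Poisson summation therefore gives
$$\sum_{i,j}I_\infty(a+i,\alpha,b+j)=\mathcal B_\alpha\big(Fe(aQ),Fe(bQ)\big).$$

The factor $I_p$ is a quadratic Gauss sum with matrix $\xi\otimes A$. Squaring it and shifting the variable gives
$$|I_p|^2\le\operatorname{meas}\{z\in\mathbb Z_p^{2n}:(\xi\otimes A)z\in\mathbb Z_p^{2n}\}\le|\Delta|_p^{-2}\nu_p(\xi)^{-n}.$$
The last step follows from the substitution $z'=(1\otimes A)z$.

(ii) The first assertion is clear. Fix $\alpha$. The set of $(a,b)\in\mathbb Q_p^2$ with $\nu_p\le p^k$ is a union of cosets of $\mathbb Z_p^2$. Its measure is at most
$$\int_{|a|_p\le p^k}\frac{p^k}{\max(1,|a|_p)}\,da\le(k+1)p^k .$$
Now multiply over $p$. ∎

*Proof of Proposition 9 in case (I).* Expand $S_F^2$ as a sum over pairs of nonzero lattice vectors.

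A dependent pair is uniquely of the form $(sz,tz)$, with $z$ in the lattice and $s>0$, $t\ne0$ coprime integers. By homogeneity,
$$\int F(sz)\,d\lambda(z)=|s|^{2-n}\sum_{m\in\mathbb Z}\int F\,d\lambda_{s^2m}\le|s|^{2-n}V. \tag{5}$$
By (3), (4) and Cauchy–Schwarz, the dependent pairs contribute $\ll\sum_{s,t}|st|^{1-n/2}V\ll V$ to $\mathbb E S_F^2$.

By (2), the independent pairs contribute $\sum_{a,\alpha,b\in\mathbb Q}I(a,\alpha,b)$. The terms with $\alpha=0$ factor, and by (2) with $r=1$ they sum to $(\mathbb ES_F)^2$. Lemma 10 and Proposition 7 now give
$$\operatorname{Var}S_F\ll V+\sum_{\nu\ge1}\tau(\nu)\nu^{1-n/2}\sum_{j\ne0}\beta_{j/\nu}(V)\ll V+VW^{\frac12+\frac1n}\sum_{\nu,j\ge1}\frac{\tau(\nu)}{(\nu j)^{(n-2)/4}}.$$
The last sum equals $\zeta(\frac{n-2}4)^3$, which is finite for $n\ge7$. ∎

## 4. Case (D)

For $n=5,6$ the preceding sum diverges. We use Hecke theory to reduce to the terms with $1/\alpha\in\mathbb Z$. This also gives the exponent in (D) for larger $n$. Throughout this section $Q$ is positive definite and $n\ge5$.

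### 4.1 Automorphic input

Let $H$ be the metaplectic double cover of $\mathrm{SL}_2(\mathbb A)$. It contains $\mathrm{SL}_2(\mathbb Q)$. Let $\omega$ be the Weil representation of $H$ on $L^2(\mathbb A^n)$ attached to $Q$ and $\mathbf e$. The rational matrices
$$\mathsf n(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad \mathsf w(\alpha)=\begin{pmatrix}0&\alpha\\-1/\alpha&0\end{pmatrix}$$
act by
$$\omega(\mathsf n(a))\varphi(x)=\mathbf e(aQ(x))\varphi(x),\qquad \omega(\mathsf w(\alpha))\varphi(x)=\int\varphi(y)\mathbf e(\alpha B(x,y))\,dy. \tag{6}$$

Let $L=4\Delta$, and let $K$ be the preimage in $H$ of the closure of $\Gamma_0(L)$ in $\mathrm{SL}_2(\widehat{\mathbb Z})$. It acts on $1_{\widehat{\mathbb Z}^n}$ by a character $\chi$. For a real Schwartz function $F$ put
$$k(h)=\langle\omega(h)\varphi,\varphi\rangle=\prod_vk_v(h_v),\qquad \theta(g,h)=\sum_{x\in\mathbb Q^n}(\omega(h)\varphi)(gx).$$

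The Cartan decomposition gives $|k_v(h)|\ll\|h\|_v^{-n/2}$. At $v=\infty$ the constant is controlled by Schwartz seminorms of $F$. Since $n>4$, every $k_v$ is integrable.

Let $\mathsf R$ denote right translation on the part of $L^2(\mathrm{SL}_2(\mathbb Q)\backslash H)$ where the kernel of the covering acts as it does in $\omega$. On this space define commuting self-adjoint operators
$$T_v=\int_{\mathrm{SL}_2(\mathbb Q_v)}\overline{k_v(h)}\,\mathsf R(h)\,dh,$$
where each $\mathrm{SL}_2(\mathbb Z_p)$ has mass one. We use three known results.

**(A) Spherical harmonics.** Under $\omega_\infty$, the space $L^2(\mathbb R^n)$ is a direct sum of holomorphic discrete series of weights $n/2+\ell$, $\ell\ge0$. These are integrable, since the weights exceed $2$. A polynomial times $e^{-2\pi Q}$ is a finite sum of weight vectors in these summands.

**(B) Deligne's bound** ([De], combined with the Shimura correspondence [Sh] for odd $n$). Let $\pi$ be a cuspidal representation whose real component is as in (A), and which contains a nonzero $(K,\chi)$-eigenvector. Then $\pi_p$ is tempered for $p\nmid L$. So its normalized spherical matrix coefficient has modulus at most $(2j+1)p^{-j}$ at $\operatorname{diag}(p^j,p^{-j})$.

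**(C) Rallis' inner product formula** for an anisotropic form ([Ra, Li]; see [GQT] for $n=5,6$). If $u$ is a cusp form in a finite sum of such representations, then
$$\mathbb E\,|\langle\theta(g,\cdot),u\rangle|^2=c_0\Big\langle T_\infty\prod_pT_p\,u,\ u\Big\rangle,$$
where $c_0>0$ depends only on the normalization of measures.

The formula in (C) is usually written for one irreducible constituent, as a standard $L$-value at $n/2-1$ times normalized local integrals. Here the Euler product converges absolutely, by (B). Orthogonal constituents contribute additively, because the unfolded doubling integral depends on $u$ only through $\langle \mathsf R(h)u,u\rangle$.

### 4.2 Domination by a Poincaré series

**Lemma 11.** *Uniformly for real Schwartz functions $F$,*
$$\operatorname{Var}S_F\ll P(F):=\sum_{\gamma\in\Gamma_0(L)}k(\gamma).$$

*Proof.* The series converges absolutely, and both sides are continuous in the Schwartz topology. So we may assume that $F$ is a polynomial times $e^{-2\pi Q}$.

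Let $\mathcal A$ be the space of $(K,\chi)$-equivariant cusp forms that involve only the finitely many discrete series and weights occurring in $F$. It is finite-dimensional. Let $\Pi$ be the orthogonal projection of $L^2$ onto the $(K,\chi)$-equivariant functions.

*The real place.* By (A) and Schur orthogonality, $k_\infty$ is a finite nonnegative combination of self-adjoint idempotents in $L^1$. Hence $T_\infty\ge0$, and $T_\infty$ vanishes off those discrete series and weights. Square-integrable holomorphic forms of weight greater than $2$ are cuspidal. So $T_\infty\Pi$ preserves $\mathcal A$ and kills $\mathcal A^\perp$.

*The finite places.* Each $T_p$ preserves $\mathcal A$. For $p\mid L$ we have $\|T_p\|\le\|k_p\|_{L^1}\ll1$.

For $p\nmid L$, the double coset of $\operatorname{diag}(p^j,p^{-j})$ has volume at most $2p^{2j}$, and $|k_p|=p^{-jn/2}$ on it. By (B), on $\mathcal A$ we have
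$$\|T_p-1\|\le\sum_{j\ge1}2(2j+1)p^{j(1-n/2)}\ll p^{-3/2}.$$
Hence $\prod_pT_p$ has norm $O(1)$ on $\mathcal A$, independently of $F$. It commutes with $T_\infty^{1/2}$, so (C) gives
$$\mathbb E\,|\langle\theta(g,\cdot),u\rangle|^2\ll\langle T_\infty u,u\rangle\qquad(u\in\mathcal A). \tag{7}$$

*Evaluation at the identity.* Since $Q$ is anisotropic, the constant term of $\theta(g,\cdot)$ is $(\omega(h)\varphi)(0)$. This does not depend on $g$. So $\theta_0(g,\cdot)=\theta(g,\cdot)-\mathbb E\theta$ is cuspidal, and by equivariance it lies in $\mathcal A$.

Let $u_*\in\mathcal A$ satisfy $\langle u,u_*\rangle=u(1)$ for all $u\in\mathcal A$. Then
$$S_F(g)-\mathbb ES_F=\theta_0(g,1)=\langle\theta(g,\cdot),u_*\rangle-\mathbb E\langle\theta(g,\cdot),u_*\rangle .$$
By (7), $\operatorname{Var}S_F\ll\langle T_\infty u_*,u_*\rangle$.

This last quantity is the value at $(1,1)$ of the continuous kernel of the finite-rank operator $T_\infty\Pi$. By unfolding, that kernel is a fixed positive multiple of
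$$\sum_{\gamma\in\mathrm{SL}_2(\mathbb Q)}\overline{k^\circ(h^{-1}\gamma h')},$$
where $k^\circ$ is $k$ restricted to the elements whose finite part lies in $K$. At $(1,1)$ the sum is $\overline{P(F)}$. In particular $P(F)\ge0$, and the lemma follows. ∎

*Proof of Proposition 9 in case (D).* We bound $P(F)$. By (6) and Poisson summation, the elements $\pm\mathsf n(i)$, $i\in\mathbb Z$, contribute
$$\int F(x)\big(F(x)+F(-x)\big)\,d\lambda\le2V.$$

If $\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}$ has $c\ne0$, then $\gamma=\mathsf n(a/c)\,\mathsf w(-1/c)\,\mathsf n(d/c)$. So $k(\gamma)=I(a/c,-1/c,d/c)$, and the corresponding $\nu$ is at least $|c|$. For fixed $c$, the pairs $(a,d)$ with $ad\equiv1 \pmod c$ fill at most $|c|$ residue classes modulo $c$. By Lemma 10(i),
$$P(F)\ll V+\sum_{c\ne0}|c|^{1-n/2}\beta_{1/c}(V).$$

Use Proposition 8 for $|c|\le W^{2/n}$, and the trivial bound $V^2$ for the other $c$. This gives
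$$P(F)\ll VW^{4/n}\log(2+V)+VW^{3/n}+V^2W^{4/n-1}\ll VW^{\kappa-1}.$$
Lemma 11 completes the proof. ∎

## 5. Proofs of the theorems

*Proof of Theorem 1.* Remove from $C$ all points that lie on no $X_m$ with $m\in\mathbb Z$ and $\mathfrak S(m)>0$. This changes neither $N(g,C)$ nor $\operatorname{vol}(C)$. By (4) we then have $V:=\lambda(C)\asymp\operatorname{vol}(C)$.

Choose $F_j\in C_c^\infty(\mathbb R^n\smallsetminus0)$ with $0\le F_j\le1$ and $F_j\to1_C$ in $L^1(\lambda)$. By (3), $S_{F_j}\to S_{1_C}$ in $L^1$. Proposition 9 and Fatou's lemma give
$$\mathbb E\,|S_{1_C}-\operatorname{vol}(C)|^2\ll VW^{\kappa-1}.$$

The image of $G\times\mathbf G(\widehat{\mathbb Z})$ is an open subset of the adelic quotient. On it $S_{1_C}(g)=N(g_\infty,C)$, and its measure projects to a fixed positive multiple of the measure on $G/\Gamma$. Restricting to this subset proves the theorem.

For primitive vectors, first remove the levels whose primitive singular series vanishes. By Möbius inversion, the primitive count is $\sum_s\mu(s)N(g,s^{-1}C)$ and the primitive volume is $\sum_s\mu(s)\operatorname{vol}(s^{-1}C)$. By (5) and the case just proved, the discrepancy of $s^{-1}C$ has $L^2$ norm
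$$\ll s^{1-n/2}(VW^{\kappa-1})^{1/2}.$$
This is summable over $s$, since $n\ge5$. ∎

The remaining arguments apply equally to primitive vectors.

*Proof of Theorem 2.* We use the dyadic argument of [Sc]. Since $\operatorname{vol}$ has no atoms, there are Borel sets $\emptyset=D_0\subset D_1\subset\cdots$ with $\operatorname{vol}(D_j)=j$, such that $D_j\subset C_i\subset D_{j+1}$ for $j=\lfloor V_i\rfloor$.

Let $Z_s(g)$ be the sum of $|N(g,E)-\operatorname{vol}E|^2$ over all the blocks
$$E=D_{(a+1)2^r}\smallsetminus D_{a2^r},\qquad a,r\ge0,\quad (a+1)2^r\le2^s.$$
By Theorem 1, $\int Z_s\ll\sum_{r\le s}2^{s-r}2^{r\kappa}\ll2^{s\kappa}$. By Borel–Cantelli, almost every $g$ satisfies $Z_s(g)\le s^22^{s\kappa}$ for all large $s$.

If $2^{s-1}\le j<2^s$, then $D_j$ is a disjoint union of at most $s$ blocks. Cauchy–Schwarz gives $|N(g,D_j)-j|\le s^{3/2}2^{s\kappa/2}$. The asymptotic formula for $C_i$ follows from the inclusions above.

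If $\operatorname{vol}(C)=\infty$, apply this to $C_i=C\cap\{1/i\le\|x\|\le i\}$. If $\operatorname{vol}(C)<\infty$, then $N(g,C)$ is finite almost everywhere by Theorem 1. ∎

*Proof of Theorem 3.* Fix $v_0\in X$ and $\varepsilon>0$. The hypersurface $X$ is smooth, and it meets each sphere centred at $v_0$ in a null set. So $b_{v_0}(r)/r^{n-1}$ extends to a positive continuous function on $[0,\infty)$. For $\eta>0$ put
$$C_M^\pm=\bigcup_{m\le M}\sqrt m\,\{w\in X:\|w-v_0\|<(1+\eta)^{\pm1}\psi(m)\}.$$
We have $\lambda_m(\sqrt mE)=m^{n/2-1}\lambda_1(E)$. Since $\psi$ is bounded, (4) gives
$$\operatorname{vol}(C_M^\pm)\asymp\sum_{m\in\mathcal M,\ m\le M}m^{n/2-1}\psi(m)^{n-1},$$
with constants independent of $M$. For small $\eta$ we also have $\operatorname{vol}(C_M^+)\le(1+\varepsilon)\operatorname{vol}(C_M^-)$ for all $M$.

Suppose $g\in G$ and $g^{-1}$ both have operator norm less than $1+\eta$, and put $v=g^{-1}v_0$. Then
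$$N(g,C^-_M)\le N_\psi(v,M)\le N(g,C_M^+),\qquad \operatorname{vol}(C_M^-)\le\Psi(v,M)\le\operatorname{vol}(C_M^+).$$

The map $g\mapsto g^{-1}v_0$ is a submersion, so Theorem 2 applies for almost every $v$ near $v_0$. In the convergent case it shows that $N_\psi(v,M)$ is bounded. In the divergent case it shows that all limit points of $N_\psi/\Psi$ lie in $[(1+\varepsilon)^{-1},1+\varepsilon]$. Cover $X$ by countably many such neighbourhoods, and let $\varepsilon\to0$ along a sequence.

In case (D) with the norm $\sqrt Q$, every $g$ is an isometry. We may then take $\eta=0$, and the error term comes directly from Theorem 2. ∎

*Proof of Corollary 4.* (a) A point $p/q\in S^d$ is reduced exactly when the vector $p$ is primitive. A sum of five or more squares primitively represents every integer over each ring of $\ell$-adic integers. Apply the primitive form of Theorem 3 with $n=d+1$, to the function that equals $\psi(q)$ at $m=q^2$ and vanishes elsewhere.

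(b) These forms have $\mathcal M=\mathbb N$. Put $m=y^2+1$. On bounded sets, $x/y$ and $x/\sqrt m$ differ by $O(y^{-2})$. Define
$$\psi^\pm(y^2+1)=\max\big(0,\ \psi(y)\pm y^{-3/2}\big),$$
and let $\psi^\pm$ vanish at all other integers. For large $y$, the solutions of the system include those counted in Theorem 3 for $\psi^-$, and are included in those counted for $\psi^+$. Since $\sum y^{n-2}y^{-3(n-1)/2}<\infty$, the series for $\psi^\pm$ converge exactly when $\sum y^{n-2}\psi(y)^{n-1}$ does.

(c) Apply Theorem 1 and Chebyshev's inequality to $C=\sqrt mE$. ∎

## 6. The variance is not linear in the volume

**Proposition 12.** *Let $Q=x_1^2+\dots+x_n^2$ with $n\ge6$ even. Then the bound of Theorem 1 fails for every $\kappa<1+2/n$.*

*Proof.* The polynomial $Y(x)=\sum x_i^4-\frac3{n+2}Q(x)^2$ is harmonic, and $|Y|\le1$ on the unit sphere. Put
$$a(m)=\sum_{x\in\mathbb Z^n,\ Q(x)=m}Y(x/\sqrt m).$$
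The numbers $m^2a(m)$ are the coefficients of a cusp form of weight $n/2+4$, which is nonzero because $a(1)\ne0$.

The Rankin–Selberg method gives $\sum_{m\le M}a(m)^2\asymp M^{n/2}$. Deligne's bound gives $a(m)\ll m^{n/4-1/2+\varepsilon}$. Hence
$$\sum_{m\le M}|a(m)|\gg M^{n/4+1/2-\varepsilon}.$$

Let $f(x)=\operatorname{sgn}(a(m))\,Y(x/\sqrt m)$ on $X_m$ for integers $1\le m\le M$, and let $f=0$ elsewhere. Then $\int f\,d{\operatorname{vol}}=0$.

The function $g\mapsto\sum_{x\in\mathbb Z^n}f(gx)$ lies in a finite-dimensional space that does not depend on $M$. Its value at $g=1$ is $\sum_{m\le M}|a(m)|$. So its mean square is $\gg M^{n/2+1-2\varepsilon}$.

Finally, $f=\int_0^1(1_{\{f>t\}}-1_{\{f<-t\}})\,dt$. By Minkowski's inequality, one of these level sets has mean square discrepancy $\gg M^{n/2+1-2\varepsilon}$. Its volume is $O(M^{n/2})$, which proves the claim. ∎

## References

[AG] M. Alam, A. Ghosh, *Quantitative rational approximation on spheres*, arXiv:2003.02243.

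[BRS] J. Bourgain, Z. Rudnick, P. Sarnak, *Spatial statistics for lattice points on the sphere I: individual results*, Bull. Iranian Math. Soc. 43 (2017).

[CK] M. Christ, A. Kiselev, *Maximal functions associated to filtrations*, J. Funct. Anal. 179 (2001).

[De] P. Deligne, *La conjecture de Weil I*, Publ. Math. IHÉS 43 (1974).

[FKMS] L. Fishman, D. Kleinbock, K. Merrill, D. Simmons, *Intrinsic Diophantine approximation on quadric hypersurfaces*, arXiv:1405.7650.

[GGN] A. Ghosh, A. Gorodnik, A. Nevo, *Metric Diophantine approximation on homogeneous varieties*, arXiv:1205.4426.

[GQT] W. T. Gan, Y. Qiu, S. Takeda, *The regularized Siegel–Weil formula (the second term identity) and the Rallis inner product formula*, Invent. Math. 198 (2014); arXiv:1207.4709.

[GS] A. Gorodnik, N. Shah, *Khinchin theorem for integral points on quadratic varieties*, arXiv:0804.3530.

[KM] D. Kleinbock, K. Merrill, *Rational approximation on spheres*, arXiv:1301.0989.

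[KY1] D. Kelmer, S. Yu, *The second moment of the Siegel transform in the space of symplectic lattices*, arXiv:1802.09645.

[KY2] D. Kelmer, S. Yu, *Second moment of the light-cone Siegel transform and applications*, arXiv:2212.11035.

[KY3] D. Kelmer, S. Yu, *Second moment of incomplete Eisenstein series revisited*, arXiv:2611.05764.

[Li] J.-S. Li, *Non-vanishing theorems for the cohomology of certain arithmetic quotients*, J. reine angew. Math. 428 (1992).

[Pf] R. Pfitscher, *Counting rational approximations on rank one flag varieties*, arXiv:2410.16508.

[Ra] S. Rallis, *Injectivity properties of liftings associated to Weil representations*, Compositio Math. 52 (1984).

[Ro] C. A. Rogers, *Mean values over the space of lattices*, Acta Math. 94 (1955).

[Sa] N. T. Sardari, *The Siegel variance formula for quadratic forms*, arXiv:1904.08041.

[Sc] W. M. Schmidt, *A metrical theorem in geometry of numbers*, Trans. Amer. Math. Soc. 95 (1960).

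[Sh] G. Shimura, *On modular forms of half integral weight*, Ann. of Math. 97 (1973).

[To] P. Tomas, *A restriction theorem for the Fourier transform*, Bull. Amer. Math. Soc. 81 (1975).

[We] A. Weil, *Sur la formule de Siegel dans la théorie des groupes classiques*, Acta Math. 113 (1965).
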